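\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\Sdd}{\mathcal{S}^{d\times d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hf}{\mathscr{C}}
\newcommand{\Comp}{\mathcal{C}}
\newcommand{\DIV}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Prob}{(\mathcal{P})}
\newcommand{\dProb}{(\mathcal{P}^*)}

\begin{document}

\title[Uniqueness and summability of optimal structures]{Uniqueness and summability of optimal elastic structures under distributed loads}
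\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stiffest elastic structure of a given cost is known to exist as a measure. For heat conduction, optimal transport shows that this measure is a uniquely determined function whenever the source is a function. This paper treats the corresponding question in elasticity, where no transport formulation is available. We prove that the optimal design is unique and absolutely continuous for every body force of bounded deformation. This holds in any dimension, in a clamped domain or in the whole space, for mass optimization with any Hooke tensor and for Anisotropic Material Design. Under arbitrary boundary conditions, the lower dimensional part of an optimal structure is shown to be self-equilibrated in the interior, wherever the load has this regularity. We also give $L^p$ estimates. For square integrable loads they cover Anisotropic Material Design and the common isotropic materials in two and three dimensions.
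\end{abstract}

\maketitle

\section{Introduction}

The compliance of an elastic body is the energy that it stores under a given static load. Minimizing it over all distributions of a prescribed amount of one material is the \textit{Mass Optimization Problem} (MOP) of Bouchitt\'e and Buttazzo \cite{BB}. If the local anisotropy is designed as well, with the trace of the Hooke tensor as the cost, we arrive at \textit{Anisotropic Material Design} (AMD), the original form of Free Material Design \cite{Ringertz,Bendsoe}. In both problems the cost bounds the design only in $L^1$. Existence has therefore been obtained either by adding a point-wise upper bound, as in \cite{Zowe}, or by admitting measures. We ask whether measures are really needed when the load is distributed, and whether the optimal design is unique.

Our point of departure is the method of Bo{\l}botowski and Lewi\'nski \cite{BL}, which builds on \cite{BB,BF}. The Hooke tensor is eliminated point by point, leaving a gauge $\rho$ on strains and its polar $\rho^0$ on stresses. The design problem then becomes the \textit{Linear Constrained Problem}
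\begin{alignat*}{2}
&\Prob\qquad & Z&=\sup\Big\{\int\pr{f,u}\ :\ \rho\big(e(u)\big)\le1\Big\}\\
&\dProb\qquad & &=\min\Big\{\int\rho^0(\tau)\ :\ -\DIV\tau=f\Big\},
\end{alignat*}
where $e(u)$ is the symmetric gradient. Up to a constant factor, the optimal mass is the measure $\rho^0(\tau)$. In \cite{BL} this is used to construct solutions. Their uniqueness and regularity are not studied there.

In the scalar case, where $e(u)$ is replaced by $\nabla u$, both questions were answered two decades ago. The optimal mass is the transport density of Monge's problem. It is unique and absolutely continuous for $f\in L^1$, by Ambrosio \cite{Ambrosio} and Feldman and McCann \cite{FM}. It belongs to $L^p$ when $f$ does, by De Pascale, Evans and Pratelli \cite{DP,DEP}; see also \cite{Santambrogio}, and \cite{DS} for Dirichlet conditions. The proofs rely on the decomposition of the flux along transport rays or, in \cite{DEP}, on the flux being parallel to a full gradient.

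Neither tool is available in elasticity. A link with optimal transport has been found for the Hessian \cite{BolBou}, but not for the symmetric gradient. The recent works \cite{BIR,AIR,Evgrafov} deal with the derivation of limit problems for light structures and with non-local versions of the design problem. To our knowledge it has not been known, even for $f\in C_c^\infty$ and the Euclidean gauge, whether the solution of $\dProb$ is unique, or whether it may contain bars and membranes. Example \ref{ex:Michell} shows that for the gauge of Michell's problem \cite{BGS} both pathologies do occur with smooth loads.

We prove that they do not occur in MOP and AMD. Recall that $f\in BD_\loc$ means that $f$ is locally integrable and $e(f)$ is a Radon measure. This includes every $f\in BV_\loc$, and so every piecewise smooth body force.
\begin{enumerate}[(i)]
\item If $f\in BD_\loc$, then in a clamped domain, in $\R^d$ or in a periodic cell there is exactly one optimal design, and it is an integrable function (Theorem \ref{thm:main}). No restriction is put on $d$, on the domain or on the Hooke tensor.
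\item Under any boundary conditions, the singular part of an optimal $\tau$ is divergence-free in each interior region where the load is in $BD_\loc$ (Theorem \ref{thm:sing}, Corollary \ref{cor:free}).
\item In a periodic cell every optimal $\tau$ satisfies $\|\tau\|_{L^p}\le C\|f\|_{L^p}$ for $2\le p<1+q_H$, where $q_H$ is an algebraic constant of the material (Theorem \ref{thm:torus}). For AMD this covers $2\le p\le5.44$ in the plane and $2\le p\le 3.69$ in space.
\item In a clamped Lipschitz domain every optimal $\tau$ lies in $L^p$ for some $p>1$, provided that $f\in W^{1,2}$, or that $f\in L^2$ and $q_H>1$ (Theorem \ref{thm:domain}).
\end{enumerate}
These results do not reach the full scalar range $f\in L^p$, $1\le p\le\infty$. What remains open is listed in Section \ref{sec:outlook}.

Transport rays are replaced by the following observation. If $u$ is admissible in $\Prob$, then so is its local average at scale $\delta$, and this average is optimal up to an error of order $\delta^2$. By convexity of the gauge, the strain then oscillates only by $O(\delta)$ in the mean with respect to the optimal mass. This is enough to renormalize the equilibrium equation, although the mass is a priori only a measure.

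Several ingredients have precedents. The commutator argument is in the spirit of DiPerna and Lions \cite{DL}. Beck, Bul\'i\v{c}ek, M\'alek and S\"uli \cite{BBMS} discard the singular part of a stress by renormalization in limiting strain models. There the strain determines the stress, whereas here it determines only its direction. Testing with a weighted Laplacian goes back to \cite{DEP}, and the algebraic condition defining $q_H$ is akin to the point-wise inequalities of Cianchi and Maz'ya \cite{CM}.

In Section \ref{sec:LCP} we reduce the design problem to $\Prob$, $\dProb$. The oscillation estimate is proved in Section \ref{sec:osc} and applied in Section \ref{sec:unique}. Section \ref{sec:Lp} is devoted to summability and Section \ref{sec:examples} to examples.

\section{The design problem and the Linear Constrained Problem}\label{sec:LCP}

\subsection{Formulation of the optimal design problem}

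Let $d\ge2$. By $\Sdd$ we denote the symmetric matrices and by $\pr{\cdot,\cdot}$ the Euclidean scalar product. The design domain $\Omega$ is an open subset of $\R^d$, possibly $\R^d$ itself, or the torus $\T$. The test displacements are $\D=C_c^\infty(\Omega;\R^d)$, so the body is clamped along $\partial\Omega$.

A \textit{gauge} $\rho$ is a convex, positively one-homogeneous function on $\Sdd$ which is positive away from $0$. Its polar is $\rho^0(\sigma)=\sup\{\pr{\sigma,\xi}:\rho(\xi)\le1\}$. The supremum in $\Prob$ is taken over $u\in\D$. The minimum in $\dProb$ is taken over finite $\Sdd$-valued measures on $\Omega$, called \textit{force fluxes}, with the equation understood in distributions.

We assume throughout that $f\in L^1_\loc(\Omega;\R^d)$ and $Z<\infty$. By the inequalities of Korn and Morrey, $Z$ is finite in each of the following cases: $\Omega$ is bounded and $f\in L^1$; $\Omega=\T$ and $f$ has zero mean; $\Omega=\R^d$ and $f$ has compact support, zero resultant and zero moment. The Hahn--Banach theorem, applied to the functional $e(u)\mapsto\int\pr{f,u}$ on a subspace of $C_0(\Omega;\Sdd)$, shows that $\dProb$ has a solution and that its value is $Z$.

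A design is a measure $\lambda=\hf m$, where $m\ge0$, $m(\Omega)\le C_0$, and $\hf(x)$ is a positive semi-definite symmetric operator on $\Sdd$. We consider two settings:
\begin{itemize}
\item[(MOP)] $\hf(x)=H$ for a fixed positive definite $H$;
\item[(AMD)] $\hf(x)$ is arbitrary with $\tr\hf(x)=1$; here we put $H=\mathrm{Id}$.
\end{itemize}
In both, the maximum of $\pr{\hf\xi,\xi}$ over the admissible tensors is
\begin{equation}\label{eq:quad}
\rho(\xi)^2=\pr{H\xi,\xi}.
\end{equation}
We minimize the compliance
\[
\Comp(\lambda)=\sup_{u\in\D}\Big\{\int\pr{f,u}-\frac12\int\pr{\hf e(u),e(u)}\,dm\Big\}.
\]
A force flux can be written as $\tau=Hn\,\mu$, with $\mu=\rho^0(\tau)$ and $\rho(n)=1$ $\mu$-a.e. The next statement is the reduction of \cite{BB,BL}, with a short proof for our boundary conditions.

\begin{proposition}\label{prop:link}
Let $Z>0$. A design is optimal if and only if it equals $\frac{C_0}{Z}\hf\mu$, where $\tau=Hn\,\mu$ solves $\dProb$, and $\hf=H$ in MOP, $\hf=n\otimes n$ in AMD.
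\end{proposition}

\begin{proof}
If $\Comp(\lambda)<\infty$, then $(\int\pr{f,u})^2\le2\Comp(\lambda)\int|\hf^{1/2}e(u)|^2dm$ on $\D$. The Riesz theorem gives $b\in L^2_m$ with $\int|b|^2dm\le2\Comp(\lambda)$ such that $\tau=\hf^{1/2}b\,m$ satisfies $-\DIV\tau=f$. By \eqref{eq:quad} we have $\rho^0(\hf^{1/2}b)\le|b|$, hence
\[
Z\le\int\rho^0(\tau)\le\int|b|\,dm\le\big(2C_0\Comp(\lambda)\big)^{1/2}.
\]
Suppose that equality holds throughout. Then $\tau$ solves $\dProb$, $|b|=Z/C_0$ and $\rho^0(\tau)=|b|m$. In AMD we also have $|\hf^{1/2}b|=|b|$, which together with $\tr\hf=1$ forces $\hf=n\otimes n$, $n=b/|b|$.

Conversely, the designs in the statement satisfy $\pr{Hn,\xi}^2\le\pr{\hf\xi,\xi}$ and $\int\pr{f,u}=\int\pr{Hn,e(u)}d\mu$. Their compliance is thus at most
\[
\int\sup_{t\in\R}\Big(t-\frac{C_0}{2Z}t^2\Big)d\mu=\frac{Z^2}{2C_0}.\qedhere
\]
\end{proof}

\subsection{Calibrated force fluxes}

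In Sections \ref{sec:osc} and \ref{sec:unique} the gauge need not be quadratic. We only assume:
\begin{itemize}
\item[(G)] $\frac12\rho^2$ is differentiable, and its gradient $N$ is Lipschitz and strongly monotone on $\Sdd$.
\end{itemize}
For \eqref{eq:quad} we have $N=H$. In general $N$ is a bi-Lipschitz bijection, with $\pr{N(\xi),\xi}=\rho(\xi)^2$ and $\rho^0(N(\xi))=\rho(\xi)$. Every force flux therefore decomposes as
\[
\tau=N(n)\,\mu,\qquad\mu=\rho^0(\tau),\qquad\rho(n)=1\quad\mu\text{-a.e.}
\]
Strong convexity of $\frac12\rho^2$ gives
\begin{equation}\label{eq:convex}
|\xi-n|^2\le C\big(1-\pr{N(n),\xi}\big)\qquad\text{whenever }\rho(n)=1,\ \rho(\xi)\le1.
\end{equation}

\begin{definition}
A force flux $\tau=N(n)\mu$ is \textit{calibrated} in an open set $O$ if there are $u_k\in C^\infty(O;\R^d)$ with $\rho(e(u_k))\le1$ and $e(u_k)\to n$ in $L^2_\mu(O)$.
\end{definition}

If $\tau$ solves $\dProb$ and $u_k$ is a maximizing sequence for $\Prob$, then
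\begin{equation}\label{eq:calib}
\int\big(1-\pr{N(n),e(u_k)}\big)d\mu=Z-\int\pr{f,u_k}\to0.
\end{equation}
By \eqref{eq:convex}, this one sequence calibrates all the solutions of $\dProb$.

\section{Oscillations of the strain along an optimal structure}\label{sec:osc}

In this section $\tau=N(n)\mu$ is calibrated in $O$, and $-\DIV\tau=f\in BD_\loc(O)$. We fix a ball $B$ compactly contained in $O$. Constants may depend on these data and on compact subsets of $B$, but not on the small parameter $\delta$.

By the inequalities of Korn and Morrey we may subtract rigid motions from $u_k$ and pass to a subsequence converging uniformly in $B$. The limit $u$ is continuous and $\rho(e(u))\le1$ a.e. Testing the equilibrium equation with $\eta u_k$ and letting $k\to\infty$ gives
\begin{equation}\label{eq:sat}
\int\eta\,d\mu+\int\pr{\tau\nabla\eta,u}=\int\eta\pr{f,u}\qquad\forall\,\eta\in C_c^\infty(B).
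\end{equation}

We shall average $u$ with a singular kernel. Let $\varphi(z)=|z|^{1-d}/|S^{d-1}|$ for $|z|<1$ and $\varphi(z)=0$ otherwise. Then $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$ is a probability density. The function $u_\delta=\varphi_\delta*u$ has the continuous strain $\varphi_\delta*e(u)$. For $\mu$-a.e. $x$ we define the defect
\[
D_\delta(x)=1-\pr{N(n(x)),e(u_\delta)(x)}.
\]
By \eqref{eq:convex},
\begin{equation}\label{eq:defect}
\int\varphi_\delta(x-y)\,|e(u)(y)-n(x)|^2dy\le CD_\delta(x).
\end{equation}

\begin{proposition}\label{prop:osc}
For every $\eta\in C_c^\infty(B)$ and all small $\delta$ we have $\int\eta^2D_\delta\,d\mu\le C\delta^2$.
\end{proposition}

\begin{proof}
Let $K$ be the radial function vanishing outside the unit ball with $\nabla K(z)=(1-|z|)\varphi(z)z/|z|$. It is integrable, and $\Delta K$ is the Dirac mass at $0$ minus $\varphi$. The function $K_\delta=\delta^{2-d}K(\cdot/\delta)$ satisfies
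\[
\|K_\delta\|_{L^1}=C\delta^2,\qquad|\nabla K_\delta|\le\delta\varphi_\delta .
\]
We have $\Delta u=\DIV G$ for the bounded symmetric field $G=2e(u)-(\tr e(u))\mathrm I$. Therefore
\begin{equation}\label{eq:rep}
u-u_\delta=\DIV(K_\delta*G).
\end{equation}
Since $\nabla K_\delta$ has zero mean, any constant may be subtracted from $G$ in \eqref{eq:rep}. Together with \eqref{eq:defect} this yields
\begin{equation}\label{eq:point}
|u(x)-u_\delta(x)|\le C\delta\int\varphi_\delta(x-y)|e(u)(y)-n(x)|\,dy\le C\delta D_\delta(x)^{1/2}.
\end{equation}

The field $\eta^2u_\delta$ and its strain are continuous, so by mollification it is an admissible test function in the equilibrium equation. We subtract the resulting identity from \eqref{eq:sat}, written for $\eta^2$:
\[
\int\eta^2D_\delta\,d\mu=\int\eta^2\pr{f,u-u_\delta}-2\int\eta\pr{\tau\nabla\eta,u-u_\delta}.
\]
By \eqref{eq:rep} the first term on the right equals $-\int\pr{e(\eta^2f),K_\delta*G}$. It is at most $C\delta^2$, because $e(\eta^2f)$ is a finite measure. By \eqref{eq:point} the second term is at most $\frac12\int\eta^2D_\delta\,d\mu+C\delta^2\int|\nabla\eta|^2d\mu$. The claim follows.
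\end{proof}

Next we mollify the force flux. Let $\psi$ be a radial probability density which is the square of a function in $C_c^\infty(B(0,\frac12))$. In particular $|\nabla\psi|^2\le C\psi$. A superscript $\delta$ will denote convolution with $\psi_\delta=\delta^{-d}\psi(\cdot/\delta)$. We put
\[
P_\delta=N\big(e(u)^\delta\big),\quad W_\delta(x)=\frac1{\delta^{d+2}}\int_{B(x,\delta/2)}D_\delta\,d\mu,\quad M_\delta(x)=\frac{\mu(B(x,\delta/2))}{\delta^{d}}.
\]
The field $P_\delta$ is bounded and locally Lipschitz. By Fubini's theorem and Proposition \ref{prop:osc}, $W_\delta$ and $M_\delta$ are bounded in $L^1_\loc(B)$ as $\delta\to0$.

\begin{lemma}\label{lem:comm}
For every Borel function $\theta$ with $|\theta|\le1$, almost everywhere in compact subsets of $B$,
\begin{gather}
\big|(\theta\tau)^\delta-(\theta\mu)^\delta P_\delta\big|^2\le C\delta^2\mu^\delta W_\delta,\qquad\mu^\delta|\nabla P_\delta|^2\le CW_\delta,\label{eq:comm1}\\
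\delta^2|\nabla(\theta\mu)^\delta|^2\le C\mu^\delta M_\delta.\label{eq:comm2}
\end{gather}
\end{lemma}

\begin{proof}
If $|x-y|<\delta/2$, then $B(x,\delta/2)\subset B(y,\delta)$, and $\varphi_\delta(y-\cdot)\ge c\delta^{-d}$ on the latter ball. Hence \eqref{eq:defect} and the Lipschitz continuity of $N$ give
\[
|P_\delta(x)-N(n(y))|^2+\delta^2|\nabla P_\delta(x)|^2\le CD_\delta(y)
\]
for $\mu$-a.e. such $y$. We integrate against $\psi_\delta(x-y)\mu(dy)$ and use the Cauchy--Schwarz inequality to obtain \eqref{eq:comm1}. The same inequality and $|\nabla\psi|^2\le C\psi$ give \eqref{eq:comm2}.
\end{proof}

\section{Absolute continuity and uniqueness of the optimal design}\label{sec:unique}

We write $\tau=\tau^a+\tau^s$ and $\mu=\mu^a+\mu^s$ for the Lebesgue decompositions, and identify absolutely continuous measures with their densities. The first result says that the two parts of a calibrated force flux exchange no force.

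\begin{theorem}\label{thm:sing}
Assume \textup{(G)}. If $\tau$ is calibrated in $O$ and $-\DIV\tau=f\in BD_\loc(O)$, then $-\DIV\tau^a=f$ and $\DIV\tau^s=0$ in $O$.
\end{theorem}

\begin{proof}
It suffices to work in the ball $B$. For $\kappa\in(0,\frac12)$ let $\beta(t)=\int_0^t(1+s)^{-\kappa}ds$. Then
\[
t|\beta''(t)|\le\kappa,\qquad0\le\beta(t)-t\beta'(t)\le\kappa t,\qquad\beta(t)\le2t^{1-\kappa}.
\]
With $m=\mu^\delta$ we define the locally Lipschitz field
\[
S_\delta=\beta'(m)\,\tau^\delta+\big(\beta(m)-m\beta'(m)\big)P_\delta .
\]
Since $\DIV\tau^\delta=-f^\delta$,
\[
\DIV S_\delta+\beta'(m)f^\delta=\beta''(m)(\tau^\delta-mP_\delta)\nabla m+\big(\beta(m)-m\beta'(m)\big)\DIV P_\delta .
\]
By Lemma \ref{lem:comm} with $\theta=1$, the right hand side is bounded by $C\kappa\,W_\delta^{1/2}(M_\delta^{1/2}+m^{1/2})$. Its $L^1$ norm on a compact set is thus at most $C\kappa$, with $C$ independent of $\delta$ and $\kappa$.

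As $\delta\to0$ we have $m\to\mu^a$, $\tau^\delta\to\tau^a$ and $P_\delta\to N(e(u))$ a.e. Moreover $|S_\delta|\le C\beta(m)$, so $S_\delta$ is locally bounded in $L^{1/(1-\kappa)}$. Hence $S_\delta$ converges in $L^1_\loc$ to
\[
S=\beta'(\mu^a)\tau^a+\big(\beta(\mu^a)-\mu^a\beta'(\mu^a)\big)N(e(u)).
\]
For each $v\in C_c^\infty(B;\R^d)$ we obtain
\[
\Big|\int\pr{S,e(v)}-\int\beta'(\mu^a)\pr{f,v}\Big|\le C\kappa .
\]
Letting $\kappa\to0$, dominated convergence gives $\int\pr{\tau^a,e(v)}=\int\pr{f,v}$.
\end{proof}

\begin{corollary}\label{cor:free}
Consider the problem $\dProb$ of \cite{BL}, in which the boundary of a bounded Lipschitz domain $\Omega$ is free, the load $F$ is a balanced measure, and $\tau$ is a measure on $\overline\Omega$. Assume \textup{(G)}. Then every solution satisfies $\DIV\tau^s=0$ in each open set $O\subset\Omega$ in which $F$ is a function of class $BD_\loc$.
\end{corollary}

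\begin{proof}
The computation \eqref{eq:calib} uses only the equality of the values of $\Prob$ and $\dProb$, which is shown in \cite[Section 3.2]{BL}. Every solution is therefore calibrated in $\Omega$.
\end{proof}

In particular, suppose that $\tau^s$ consists in $O$ of a single smooth bar with unit tangent $t$ and axial force $F_a\neq0$. Then $F_at$ is constant along the bar. The bar is straight and cannot end inside $O$. The same argument applies to any other boundary conditions for which there is no duality gap.

To compare two solutions we need a second renormalization.

\begin{proposition}\label{prop:renorm}
Under the assumptions of Theorem \ref{thm:sing}, let $\tau$ be absolutely continuous. If $|\theta|\le1$ and $\DIV(\theta\tau)=0$ in $O$, then $\DIV(|\theta|\tau)=0$ in $O$.
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1)$ and let $b(t)=(t^2+\kappa^2)^{1/2}$, so that $0\le b-tb'\le\kappa$ and $0\le b''\le1/\kappa$. On the open set where $m=\mu^\delta>0$ we put
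\[
t_\delta=\frac{(\theta\mu)^\delta}{m},\qquad S_\delta=b'(t_\delta)(\theta\tau)^\delta+\big(b(t_\delta)-t_\delta b'(t_\delta)\big)\tau^\delta,
\]
and we put $S_\delta=0$ elsewhere. We have $|S_\delta|\le Cm$ and $m|\nabla t_\delta|\le|\nabla(\theta\mu)^\delta|+|\nabla m|$. Thus $S_\delta$ is locally Lipschitz, and its gradient vanishes a.e. on $\{m=0\}$. On $\{m>0\}$,
\begin{equation}\label{eq:divS}
\DIV S_\delta=-\big(b(t_\delta)-t_\delta b'(t_\delta)\big)f^\delta+b''(t_\delta)\big((\theta\tau)^\delta-t_\delta\tau^\delta\big)\nabla t_\delta .
\end{equation}
Observe that
\[
(\theta\tau)^\delta-t_\delta\tau^\delta=\big[(\theta\tau)^\delta-(\theta\mu)^\delta P_\delta\big]-t_\delta\big[\tau^\delta-mP_\delta\big].
\]
By \eqref{eq:comm1}, the last term in \eqref{eq:divS} is at most $C\kappa^{-1}(W_\delta R_\delta)^{1/2}$, where
\[
R_\delta=\frac{\delta^2}{m}\big(|\nabla(\theta\mu)^\delta|^2+|\nabla m|^2\big)\ \text{ on }\{m>0\},\qquad R_\delta=0\ \text{ elsewhere}.
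\]

We claim that $R_\delta\to0$ in $L^1_\loc$. By \eqref{eq:comm2}, $R_\delta\le CM_\delta$, and $M_\delta$ converges in $L^1_\loc$ because $\mu$ is a function. So it is enough to show convergence a.e. Let $x$ be a Lebesgue point of $\mu$ and $\theta\mu$. If $\mu(x)=0$, then $M_\delta(x)\to0$. If $\mu(x)>0$, then $m(x)\to\mu(x)$, while $\delta\nabla m(x)$ and $\delta\nabla(\theta\mu)^\delta(x)$ tend to zero. This proves the claim.

Finally, $S_\delta\to b(\theta)\tau$ a.e., and also in $L^1_\loc$ since $|S_\delta|\le Cm$. Passing to the limit in \eqref{eq:divS} we find
\[
\Big|\int b(\theta)\pr{\tau,e(v)}\Big|\le\kappa\int|f||v|\qquad\forall\,v\in C_c^\infty(B;\R^d).
\]
It remains to let $\kappa\to0$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\Omega$ be any open subset of $\R^d$, or the torus. Assume \textup{(G)}, $f\in BD_\loc(\Omega)$ and $Z<\infty$. Then $\dProb$ has exactly one solution, and it belongs to $L^1(\Omega;\Sdd)$.

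In particular, for $f\ne0$ each of the problems MOP and AMD has exactly one optimal design, and this design is an integrable function.
\end{theorem}

\begin{proof}
Let $\tau$ be a solution. By \eqref{eq:calib} and Theorem \ref{thm:sing}, $\tau^a$ is admissible in $\dProb$. Since $\int\rho^0(\tau)=\int\rho^0(\tau^a)+\int\rho^0(\tau^s)$, minimality forces $\tau^s=0$.

Let $\tau_1,\tau_2$ be solutions with masses $\mu_1,\mu_2$, and let $u_k\in\D$ be a maximizing sequence for $\Prob$. Put $\mu=\frac12(\mu_1+\mu_2)$. The strains $e(u_k)$ converge in $L^2_{\mu_1}$ and in $L^2_{\mu_2}$, hence in $L^2_\mu$. Denoting the limit by $n$, we have $\tau_i=N(n)\mu_i$. The solution $\tau=N(n)\mu$ and the function $\theta=(\mu_1-\mu_2)/(\mu_1+\mu_2)$ satisfy $\DIV(\theta\tau)=0$. By Proposition \ref{prop:renorm} also $\DIV(|\theta|\tau)=0$. Testing with $u_k$ gives
\[
0=\int|\theta|\pr{N(n),e(u_k)}\,d\mu\ \to\ \int|\theta|\,d\mu ,
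\]
so $\mu_1=\mu_2$ and $\tau_1=\tau_2$. The last assertion follows from Proposition \ref{prop:link}.
\end{proof}

For such loads the design problems are therefore well posed in their original form, over functions, with no upper bound on the density.

\section{Summability of the optimal mass}\label{sec:Lp}

\subsection{Statement of the estimates}

From now on $\rho$ is the quadratic gauge \eqref{eq:quad}, and $\Omega$ is the torus or a bounded Lipschitz domain. We put $w=1$ in the first case and $w=\operatorname{dist}(\cdot,\partial\Omega)$ in the second. On the torus $f$ has zero mean.

Since $\Delta v=2\DIV e(v)-\nabla\tr e(v)$, the expression
\[
Q_q(v)=\sum_{l=1}^d\pr{H\partial_le(v),\partial_le(v)}+q\,\pr{\DIV(He(v)),\Delta v}
\]
is, at each point, a quadratic form in $\nabla e(v)$. Let $q_H\in(0,\infty]$ be the supremum of those $q>0$ for which this form is positive definite. As $Q_0$ is positive definite, for each $q<q_H$ there is $c>0$ such that
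\begin{equation}\label{eq:cordes}
Q_t(v)\ge c\,|\nabla e(v)|^2\qquad\forall\,t\in[0,q].
\end{equation}
For isotropic materials $q_H$ is estimated in Example \ref{ex:iso}.

\begin{theorem}\label{thm:torus}
Let $\Omega=\T$, $2\le p<1+q_H$ and $f\in L^p$. Then every solution of $\dProb$ belongs to $L^p$ and satisfies $\|\tau\|_{L^p}\le C(d,H,p)\|f\|_{L^p}$.
\end{theorem}

\begin{theorem}\label{thm:domain}
There is $p=p(\Omega,H)>1$ such that every solution of $\dProb$ belongs to $L^p(\Omega)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $f\in W^{1,2}(\Omega)$;
\item $f\in L^2(\Omega)$ and $q_H>1$.
\end{enumerate}
\end{theorem}

\subsection{A regularized problem}

For rough loads we do not know that the solution is unique. To reach every solution we perturb the gauge. Fix $h\in C_c^\infty(\Omega)$ and put $g=1+\varepsilon h$, with $\varepsilon>0$ so small that $g>0$ and
\[
\gamma:=\|g^2-1\|_{C^2}\le\tfrac12 .
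\]
Let $\zeta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $k\ge2$ put $\alpha_k(t)=1/k+k\zeta(kt)$, and consider the system
\begin{equation}\label{eq:reg}
-\DIV T_k=f,\quad T_k=a_kHe(u_k),\quad a_k=\alpha_k(s_k-g^2),\quad s_k=\rho(e(u_k))^2 .
\end{equation}
The stress is a Lipschitz, strongly monotone function of the strain, and it depends smoothly on $x$. So for $f\in L^2$ there is a unique solution $u_k\in W_0^{1,2}(\Omega)$; on the torus we take it with zero mean. Difference quotients and Korn's inequality give $u_k\in W^{2,2}_\loc$. We shall often use that
\begin{equation}\label{eq:range}
a_k>1/k\ \Rightarrow\ s_k>g^2\ge\tfrac12,\qquad a_k<k\ \Rightarrow\ s_k<g^2+1/k\le2 .
\end{equation}

\begin{lemma}\label{lem:limit}
The quantities $\int a_ks_k$ and $\|u_k\|_{W^{1,2}}$ are bounded by a constant depending only on $\Omega,H,f$. Along a subsequence the following holds.
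\begin{enumerate}[(i)]
\item $u_k/w\to u/w$ in $L^2(\Omega)$, where $|u|\le C(\Omega,H)\,w$.
\item Suppose that $p>1$ and, for every $L>1$,
\begin{equation}\label{eq:goal}
\limsup_k\int a_k\min(a_k,L)^{p-1}s_k\le M^p .
\end{equation}
Then $-\int h\,d\mu\le CM\|h\|_{L^{p'}}$ for the mass $\mu$ of every solution of $\dProb$, with an absolute constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\int a_ks_k=\int\pr{f,u_k}\le C\|f\|_{L^2}(\int s_k)^{1/2}$. By \eqref{eq:range}, $\int s_k\le2|\Omega|+k^{-1}\int a_ks_k$. This gives the bounds. It also shows that the integral of $s_k$ over $\{s_k\ge g^2+1/k\}$ is $O(1/k)$. Along a subsequence $u_k\to u$ weakly in $W^{1,2}$ and strongly in $L^2$, and $\rho(e(u))\le g$ a.e.

On the torus, (i) now follows from the inequalities of Korn and Morrey. In a domain we extend $u$ by zero. Given $x\in\Omega$, consider the ball of radius $r=2w(x)$ centred at a nearest boundary point. By the same inequalities, $u$ differs there from a rigid motion by at most $Cr$. Since $u$ vanishes on a fixed fraction of the ball, this rigid motion is itself bounded by $Cr$ on the ball. Hence $|u(x)|\le Cw(x)$.

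Next we apply the inequalities of Hardy and Korn to $u_k-u$, multiplied by a cut-off of the strip $\{w<2t\}$:
\[
\int_{\{w<t\}}\frac{|u_k-u|^2}{w^2}\le C\int_{\{w<2t\}}|e(u_k-u)|^2+\frac C{t^2}\|u_k-u\|_{L^2}^2 .
\]
The upper limit of the right hand side is at most $C|\{w<2t\}|$, which is small with $t$. This proves (i).

For (ii), let $T$ be a weak-* limit of $T_k$. Then $-\DIV T=f$, so $\int\rho^0(T)\ge Z$. We have $\rho^0(T_k)=a_ks_k^{1/2}$, and $gs_k^{1/2}\le s_k$ wherever $a_k>1/k$. Therefore
\[
\int g\,\rho^0(T)\le\lim_k\int a_ks_k=\int\pr{f,u}.
\]
The field $u$ is a uniform limit of fields $v_j\in\D$ with $\rho(e(v_j))\le g+o(1)$. On the torus we simply mollify. In a domain we first multiply $u$ by $\chi_j=\min\{1,(2+j^{-1}\log w)_+\}$, which is possible because $|\nabla\chi_j||u|\le C/j$. Testing a solution of $\dProb$ with $v_j$ gives
\[
\int\pr{f,u}\le\int g\,d\mu=Z+\varepsilon\int h\,d\mu .
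\]
The three inequalities together yield $\int h\,\rho^0(T)\le\int h\,d\mu$.

It remains to bound $T$. We split $T_k$ over the sets $\{a_k\le L\}$ and $\{a_k>L\}$. By \eqref{eq:range} and \eqref{eq:goal}, as $k\to\infty$ the first part has $L^p$ norm at most $CM$, and the second has mass at most $CM^pL^{1-p}$; both are measured by $\rho^0$. Letting $k\to\infty$ and then $L\to\infty$ gives $\|\rho^0(T)\|_{L^p}\le CM$. H\"older's inequality completes the proof.
\end{proof}

If \eqref{eq:goal} holds for every $h$ with one and the same $M$, then by duality $\|\mu\|_{L^p}\le CM$. We shall verify it by means of two weighted inequalities. In the next lemma we drop the index $k$ and write $e=e(u_k)$.

\begin{lemma}\label{lem:weights}
Let $q<q_H$. Let $\Phi\in C^1([0,\infty))$ be convex, with $\Phi(0)=0$ and $\Phi'$ non-negative and bounded. Assume that $\Psi(t):=t\Phi'(t)-\Phi(t)\le q\Phi(t)$. Let $\eta=1$ on the torus, and $\eta=(w-t)_+$ with $t>0$ in a domain. Then
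\begin{align}
c\int\eta^2\Phi(a)|\nabla e|^2&\le-\int\eta^2\Phi'(a)\pr{f,\Delta u_k}+C\int|\nabla\eta|^2\Phi(a)s+C\gamma\int\Phi(a),\label{eq:E1}\\
\int\Phi(a)s&\le\int\Phi'(a)|f||u_k|+C\Big(\int w^2\Psi(a)|\nabla e|^2\Big)^{\frac12}\Big(\int\Psi(a)\frac{|u_k|^2}{w^2}\Big)^{\frac12},\label{eq:E2}
\end{align}
where $c,C>0$ depend only on $\Omega,H,q$.
\end{lemma}

\begin{proof}
By convexity $\Psi\ge0$. Let $S=\Phi(a)He\in W^{1,2}_\loc$ and $A=\DIV(He)$. The system \eqref{eq:reg} reads $He\,\nabla a=-f-aA$, whence
\begin{equation}\label{eq:divPhi}
\DIV S=-\Phi'(a)f-\Psi(a)A .
\end{equation}
Two integrations by parts give
\[
\int\eta^2\pr{\DIV S,\Delta u_k}=\int\eta^2\sum_l\pr{\partial_lS,\partial_le}+2\int\eta\Big(\sum_l\partial_l\eta\,\pr{S,\partial_le}-\pr{S\nabla\eta,\Delta u_k}\Big).
\]
This is first checked for a smooth field in place of $u_k$, and then follows by density in $W^{2,2}_\loc$. Further,
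\[
\sum_l\pr{\partial_lS,\partial_le}=\Phi(a)Q_0(u_k)+\tfrac12\pr{\nabla\Phi(a),\nabla s}\ge\Phi(a)Q_0(u_k)+\tfrac12\pr{\nabla\Phi(a),\nabla g^2},
\]
because $\Phi(a)$ is a non-decreasing function of $s-g^2$. After an integration by parts, the last term contributes at least $-C\gamma\int\Phi(a)$. By \eqref{eq:cordes} and $0\le\Psi\le q\Phi$,
\[
\Phi(a)Q_0(u_k)+\Psi(a)\pr{A,\Delta u_k}\ge c\,\Phi(a)|\nabla e|^2 .
\]
The terms containing $\nabla\eta$ are bounded by $C\int\eta|\nabla\eta|\Phi(a)s^{1/2}|\nabla e|$. Inserting \eqref{eq:divPhi} and using Young's inequality we obtain \eqref{eq:E1}.

Taking $\Phi(t)=t$ in \eqref{eq:E1} shows that $w\nabla e\in L^2(\Omega)$ for fixed $k$. So $w\DIV S\in L^2(\Omega)$, and Hardy's inequality allows us to test \eqref{eq:divPhi} with $u_k$. This gives \eqref{eq:E2}.
\end{proof}

\subsection{Proofs of the estimates}

In both proofs we fix $L>1$ and put
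\[
b_k=\min(a_k,L),\qquad Y=\limsup_k\int\Phi(a_k)s_k .
\]
The number $Y$ is finite because $\Phi'$ is bounded. By \eqref{eq:range}, $\limsup_k\int\Phi(a_k)\le2Y$. The functions $\Phi'$ and $\Psi$ will be bounded. Hence, by Lemma \ref{lem:limit}(i), we may replace $|u_k|$ by $Cw$ in \eqref{eq:E2} when passing to the upper limit. No constant will depend on $L$, $h$ or $\varepsilon$.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Take $\Phi'(t)=p\min(t,L)^{p-1}$ and $q=p-1$. Then
\[
b_k^p\le a_kb_k^{p-1}\le\Phi(a_k),\qquad\Psi(a_k)=(p-1)b_k^p .
\]
By \eqref{eq:E1} and Young's inequality,
\[
\int\Phi(a_k)|\nabla e(u_k)|^2\le C\int b_k^{p-2}|f|^2+C\gamma\int\Phi(a_k).
\]
By H\"older's inequality the upper limit of the right hand side is at most $CY^{1-2/p}\|f\|_{L^p}^2+C\gamma Y$. Now \eqref{eq:E2} gives
\[
Y\le CY^{1-1/p}\|f\|_{L^p}+C\gamma^{1/2}Y .
\]
Given $h$, we choose $\varepsilon$ so small that $C\gamma^{1/2}\le\frac12$. Then $Y\le C\|f\|_{L^p}^p$, which is \eqref{eq:goal} with $M=C\|f\|_{L^p}$.
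\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Let $0<\vartheta\le\min\{1,q_H/2\}$ and $p=1+\vartheta$. We take
\[
\Phi'(t)=\max\{1,\min(t,L)^\vartheta\}\ \text{ in case (a)},\qquad\Phi'(t)=\min\{t,t^\vartheta,L^\vartheta\}\ \text{ in case (b)}.
\]
In case (a) we have $\Psi\le\vartheta\Phi$, so Lemma \ref{lem:weights} applies with $q=\min\{1,q_H/2\}$. In case (b) the function $\Phi'$ is concave and vanishes at zero, so $\Psi\le\Phi$ and the lemma applies with $q=1$. In both cases
\begin{equation}\label{eq:Phi}
\Psi\le\Phi,\qquad\Psi(a_k)\le1+\vartheta b_k^p,\qquad a_kb_k^{\vartheta}\le2\Phi(a_k)\ \text{ where }a_k\ge1 .
\end{equation}
Together with \eqref{eq:range} this yields
\begin{equation}\label{eq:X}
\limsup_k\int\big(b_k^p+a_kb_k^{\vartheta}s_k\big)\le C(1+Y).
\end{equation}
Below, $C$ depends only on $\Omega$ and $H$, while $C_f$ may also depend on $f$.

We estimate the load term in \eqref{eq:E1}. In case (b) we have $(\Phi')^2\le2\Phi$, and Young's inequality suffices. In case (a) we write $\Phi'=1+(\Phi'-1)$. Here $(\Phi'-1)^2\le2\Phi$, and
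\[
-\int\eta^2\pr{f,\Delta u_k}=\int\pr{\nabla(\eta^2f),\nabla u_k}\le C_f .
\]
Letting $\eta$ increase to $w$, in either case we obtain
\[
\limsup_k\int w^2\Phi(a_k)|\nabla e(u_k)|^2\le C_f+CY .
\]
We insert this into \eqref{eq:E2}. By \eqref{eq:Phi}, \eqref{eq:X} and $\Phi'(a_k)^2\le1+b_k^p$,
\[
Y\le C_f(1+Y)^{1/2}+C(C_f+Y)^{1/2}(1+\vartheta Y)^{1/2}\le C_f(1+Y)^{1/2}+C\vartheta^{1/2}Y .
\]
We fix $\vartheta$ so that $C\vartheta^{1/2}\le\frac12$. Then $Y\le C_f$, and \eqref{eq:goal} follows from \eqref{eq:X}.
\end{proof}

\section{Case study and examples}\label{sec:examples}

\begin{example}[\textbf{Isotropic materials and Anisotropic Material Design}]\label{ex:iso}
Up to a factor, an isotropic Hooke tensor reads $H\xi=\xi+\varkappa(\tr\xi)\mathrm I$. AMD corresponds to $\varkappa=0$. With $x=\DIV e(v)$ and $y=\nabla\tr e(v)$,
\[
Q_q(v)=|\nabla e(v)|^2+\varkappa|y|^2+q\pr{x+\varkappa y,\,2x-y}.
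\]
We project the tensor $\partial_le_{ij}$ orthogonally onto the tensors of the form $\alpha_l\delta_{ij}+\beta_i\delta_{jl}+\beta_j\delta_{il}$. The remainder has $x=y=0$, and the squared norm of the projection is
\[
\frac{2d|x|^2-4\pr{x,y}+(d+1)|y|^2}{(d+2)(d-1)} .
\]
Hence $Q_q$ is positive definite as soon as the following form is:
\begin{align*}
d=2:&\quad(1+2q)|x|^2+(2\varkappa q-q-1)\pr{x,y}+\big(\tfrac34+\varkappa-\varkappa q\big)|y|^2,\\
d=3:&\quad\big(\tfrac35+2q\big)|x|^2+\big(2\varkappa q-q-\tfrac25\big)\pr{x,y}+\big(\tfrac25+\varkappa-\varkappa q\big)|y|^2 .
\end{align*}
For AMD, Theorem \ref{thm:torus} therefore holds in the ranges
\[
2\le p<3+\sqrt6\quad(d=2),\qquad2\le p<\tfrac15\big(11+2\sqrt{14}\big)\quad(d=3).
\]
For MOP we have $q_H>1$ if $-\frac12<\varkappa<\frac52$ in the plane, and if $|10\varkappa-7|<2\sqrt{26}$ in space. In terms of the Poisson ratio $\nu$, we have $\varkappa=\nu/(1-\nu)$ in plane stress and $\varkappa=\nu/(1-2\nu)$ in space. This covers all $-1<\nu\le\frac12$ in plane stress, and $-0.88\le\nu\le0.38$ in space. For these materials a square integrable load never produces a bar or a membrane in a clamped Lipschitz domain.
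\end{example}

\begin{example}[\textbf{No gain of integrability}]
Consider AMD on the torus. Let $\phi=\phi(x_2)\ge0$ be integrable, and put
\[
\tau=\cos(2\pi x_1)\,\phi(x_2)\,e_1\otimes e_1,\qquad f=-\DIV\tau=2\pi\sin(2\pi x_1)\,\phi(x_2)\,e_1 .
\]
The periodic field $u=U(x_1)e_1$ with $U'=\operatorname{sign}\cos(2\pi x_1)$ satisfies $|e(u)|\le1$ and $\int\pr{f,u}=\int|\tau|$. So $\tau$ is optimal, and it has exactly the integrability of $f$. The exponent in the conclusion of Theorem \ref{thm:torus} cannot be raised.
\end{example}

\begin{example}[\textbf{The Michell gauge}]\label{ex:Michell}
Let $\Omega=\R^2$ and let $\rho$ be the spectral norm, which violates (G). It arises in the Fibrous Material Design of \cite{BL}. Take $\phi\in C_c^\infty(\R^2)$ with $\phi\ge0$ and $\phi=1$ in the unit disc, and let $f=-\nabla\phi$.

Testing with truncations of $u(x)=x$ shows that every admissible $\tau$ satisfies $\int\tr\tau=2\int\phi$. Moreover $\rho^0(\tau)\ge\tr\tau$, with equality for $\tau\ge0$. Thus every positive semi-definite admissible $\tau$ is optimal. Let $\chi\ge0$ be smooth and supported in the unit disc, with $\chi(0)>0$. For small $t>0$ the force flux
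\[
\tau_t=\phi\,\mathrm I+t\operatorname{cof}\nabla^2\big(\chi(x)|x_1|\big)
\]
is admissible and positive semi-definite. Its singular part is a bar on the line $x_1=0$ with the non-constant axial force $2t\chi$. So without (G) uniqueness, absolute continuity and Theorem \ref{thm:sing} may all fail for smooth loads.
\end{example}

\section{The remaining cases}\label{sec:outlook}

Theorem \ref{thm:main} settles uniqueness and absolute continuity for loads of bounded deformation. For rougher loads our answer is partial. We obtain absolute continuity when $f\in L^2$ and $q_H>1$, but we do not prove uniqueness in that case, and we have no result for general $f\in L^1$. We also do not know whether the restriction $p<1+q_H$ is necessary, and in particular whether a bounded load on the torus gives a bounded optimal mass. In the scalar case the term multiplied by $q$ in $Q_q$ is a square, and no such restriction appears.

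When part of the boundary is free, Corollary \ref{cor:free} describes only the interior. Material may then concentrate on the boundary, as it does for heat conduction in non-convex domains.

\begin{thebibliography}{99}
\footnotesize
\bibitem{Ambrosio} L. Ambrosio, Lecture notes on optimal transport problems, Lecture Notes in Math. 1812, Springer, 2003.
\bibitem{AIR} D. Andreakis, F. Iurlano, F. Rindler, Shape optimization of light structures with general Hooke's laws, arXiv:2609.08732.
\bibitem{BIR} J.-F. Babadjian, F. Iurlano, F. Rindler, Shape optimization of light structures and the vanishing mass conjecture, Duke Math. J. 172 (2023).
\bibitem{BBMS} L. Beck, M. Bul\'i\v{c}ek, J. M\'alek, E. S\"uli, On the existence of integrable solutions to nonlinear elliptic systems and variational problems with linear growth, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Bendsoe} M. P. Bends{\o}e, J. M. Guedes, R. B. Haber, P. Pedersen, J. E. Taylor, An analytical model to predict optimal material properties in the context of optimal structural design, J. Appl. Mech. 61 (1994).
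\bibitem{BolBou} K. Bo{\l}botowski, G. Bouchitt\'e, Kantorovich--Rubinstein duality theory for the Hessian, arXiv:2412.00516.
\bibitem{BL} K. Bo{\l}botowski, T. Lewi\'nski, Setting the Free Material Design problem through the methods of optimal mass distribution, arXiv preprint, April 2020.
\bibitem{BB} G. Bouchitt\'e, G. Buttazzo, Characterization of optimal shapes and masses through Monge--Kantorovich equation, J. Eur. Math. Soc. 3 (2001).
\bibitem{BF} G. Bouchitt\'e, I. Fragal\`a, Optimality conditions for mass design problems and applications to thin plates, Arch. Ration. Mech. Anal. 184 (2007).
\bibitem{BGS} G. Bouchitt\'e, W. Gangbo, P. Seppecher, Michell trusses and lines of principal action, Math. Models Methods Appl. Sci. 18 (2008).
\bibitem{CM} A. Cianchi, V. Maz'ya, Optimal second-order regularity for the $p$-Laplace system, J. Math. Pures Appl. 132 (2019).
\bibitem{DEP} L. De Pascale, L. C. Evans, A. Pratelli, Integral estimates for transport densities, Bull. London Math. Soc. 36 (2004).
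\bibitem{DP} L. De Pascale, A. Pratelli, Sharp summability for Monge transport density via interpolation, ESAIM Control Optim. Calc. Var. 10 (2004).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).
\bibitem{DS} S. Dweik, F. Santambrogio, Summability estimates on transport densities with Dirichlet regions on the boundary via symmetrization techniques, ESAIM Control Optim. Calc. Var. 24 (2018).
\bibitem{Evgrafov} A. Evgrafov, Free-material optimization in a peridynamic world, arXiv:2610.19776.
\bibitem{FM} M. Feldman, R. J. McCann, Uniqueness and transport density in Monge's mass transportation problem, Calc. Var. Partial Differential Equations 15 (2002).
\bibitem{Ringertz} U. T. Ringertz, On finding the optimal distribution of material properties, Struct. Optim. 5 (1993).
\bibitem{Santambrogio} F. Santambrogio, Absolute continuity and summability of transport densities: simpler proofs and new estimates, Calc. Var. Partial Differential Equations 36 (2009).
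\bibitem{Zowe} J. Zowe, M. Ko\v{c}vara, M. P. Bends{\o}e, Free material optimization via mathematical programming, Math. Program. 79 (1997).
\end{thebibliography}

\end{document}
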